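\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Gt}{\mathrm G_2}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Coassociative Submanifolds with Prescribed Topology]
{Coassociative Submanifolds of $\R^7$\\ with Prescribed Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete immersed coassociative $4$-folds in $\R^7$ with conical ends and prescribed diffeomorphism type. Suppose that a closed oriented $4$-manifold $X$, with finitely many points removed, is coassociative with $Q$ planar ends, its other ends being asymptotic to Lawson--Osserman cones. Then $\chi(X)+3\sigma(X)=2Q$. We prove that this condition is also sufficient whenever $Q\geq4$. In particular, every simply connected closed smooth $4$-manifold with $b_2\geq6$ occurs, for a suitable orientation.
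\end{abstract}

\maketitle

\section{Introduction}

Coassociative submanifolds form one of the exceptional calibrated geometries found by Harvey and Lawson~\cite{HL}. Those in $\R^7$ with conical ends are the local models used to smooth singular coassociatives in $\Gt$ manifolds~\cite{L3}. Their deformation theory is well developed~\cite{L2}, but there are few ways to produce them. To our knowledge, the known examples come from complex surfaces in $\C^3$, from special Lagrangian $3$-folds, or from imposing a symmetry or a ruling~\cite{HL,F,L1}, followed by deformation.

Ionel, Karigiannis and Min-Oo~\cite{IKM} regard $\R^7$ as a bundle of $2$-forms over $\R^4$ and look for calibrated sub-bundles over a surface. They obtain an associative from every minimal surface. The corresponding coassociative bundle exists only over special surfaces, and is itself a complex surface~\cite[Section 4.2]{IKM}. An ansatz of this kind also fixes the topology in advance. Here we keep the description of $\R^7$ as a bundle, replace sub-bundles by branched multisections, and ask which $4$-manifolds can occur.

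We allow two kinds of end, modelled on a plane and on the Lawson--Osserman cone~\cite{LO}. Both cones have link $S^3$, so adding one point at each end gives a closed oriented $4$-manifold $X$. In Theorem~\ref{necthm} we show that the number $Q$ of planar ends satisfies
\begin{equation}\label{maineq}
\chi(X)+3\sigma(X)=2Q .
\end{equation}
Our main result, Theorem~\ref{mainthm}, is the converse for $Q\geq4$: \emph{every closed connected oriented smooth $4$-manifold with $\chi+3\sigma\geq8$, after finitely many points are removed, has a proper coassociative immersion in $\R^7$ with such ends.} There is no further condition on the fundamental group, the intersection form or the smooth structure. Examples are given in Section~\ref{exsec}.

The proof has an analytic and a topological half. Harvey and Lawson found a coassociative $S^3\times\R$ with one end of each kind, which we review in Section~\ref{necksec}. Seen from its planar end, a small copy of it is a point source for the linearized equation, and attaching it only punctures the manifold. In Theorem~\ref{corrthm} we use many such sources to make an almost coassociative immersion exactly coassociative. In Sections~\ref{coversec} and~\ref{mainsec} we build an almost coassociative immersion from a branched cover $X\to S^4$ of degree $Q$. The only obstruction is an Euler number along the ramification surface, and it vanishes exactly when~\eqref{maineq} holds.

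Our examples are immersed, and we have no useful bound on their number of Lawson--Osserman ends. The method does not decide which manifolds occur for $0\leq Q\leq3$.

Several ideas come from earlier work. Cancelling an error with a cloud of small standard pieces goes back to Taubes~\cite{T}; see also~\cite{D1,Ka}. Fakhi and Pacard~\cite{FP} added ends to minimal hypersurfaces by gluing. Multivalued harmonic forms as models for branched calibrated submanifolds appear in~\cite{D2,He}. The covers we start from are Piergallini's~\cite{P}, and the covering move we apply to them is due to Montesinos~\cite{Mo}.

\section{Almost Coassociative Immersions in $\R^7$}\label{setupsec}

We write points of $\R^7=\R^4\oplus\R^3$ as $(x,y)$ and put
\begin{gather*}
\omega_1=dx_{01}+dx_{23},\qquad \omega_2=dx_{02}+dx_{31},\qquad \omega_3=dx_{03}+dx_{12},\\
\ph=dy_{123}-\sum dy_i\wedge\omega_i=d\mu,\qquad \mu=y_1\,dy_{23}-\sum y_i\omega_i .
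\end{gather*}
Thus $\R^3=\Lambda^2_+\R^4$, and $\mathrm{SO}(4)$ preserves $\ph$. This is the structure of~\cite{IKM} with the orientation of $\R^4$ reversed. A $4$-plane is coassociative if $\ph$ vanishes on it. The group $\Gt$ acts transitively on these planes. We orient each so that $V\mapsto\iota_V\ph$ maps its normal space isomorphically onto $\Lambda^2_+$, as in~\cite{M}. A plane on which $\ph$ is small is close to a coassociative plane and inherits an orientation.

With $z_1=x_0+ix_1$, $z_2=x_2+ix_3$ and $z_3=y_2-iy_3$ we have
\begin{equation}\label{cxeq}
\ph=-dy_1\wedge\left(\omega_1+\tfrac i2dz_3\wedge d\bar z_3\right)-\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3).
\end{equation}
So each orthogonal complex structure $J$ on $\R^4$ compatible with the orientation determines a complex line $E_J\subset\R^3$, orthogonal to its K\"ahler form, with $E_J\cong(\Lambda^2_{\C}\R^4)^{-1}$. Complex surfaces in $\R^4\oplus E_J$ are coassociative.

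An end is \emph{asymptotic with rate $\lambda<1$} to a cone if it is parametrized over the exterior of a ball in that cone by $p\mapsto p+p_0+O(|p|^\lambda)$, with the corresponding bounds on all derivatives.

Let $f:L\to\R^7$ be an immersion of a $4$-manifold, complete in the induced metric. A \emph{scale} is a function $\tau>0$ such that on each ball $B(p,\tau(p))$ the map $f/\tau(p)$ is a graph over a $4$-plane with uniformly bounded derivatives up to order five. A \emph{weight} is a function $w>0$. Both $\tau$ and $w$ are required to vary by at most a fixed factor on these balls. We set
\[
\|\psi\|_{k,w}=\sup_p\frac1{w(p)}\Big(\sum_{j\leq k}\tau^j|\nabla^j\psi|+\tau^{k+\frac12}[\nabla^k\psi]_{\frac12,\,B(p,\tau)}\Big).
\]
Pointwise $O$-estimates are understood to include derivatives, each costing a factor $\tau^{-1}$. For $2$-forms we use the norm
\[
\|\beta\|=\|\beta\|_{0,w}+\|d\beta\|_{0,w/\tau}.
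\]
A \emph{corrector} is a linear map $P$ from $2$-forms to self-dual $2$-forms such that $dP\beta=d\beta$ and $\|P\beta\|_{1,w}\leq C\|\beta\|$.

\begin{lemma}\label{pertlemma}
Suppose that $f^*\ph=d\beta$ and that there is a corrector $P$. Let $\Lambda=\sup w/\tau$. There are $c_0,C>0$, depending only on the constants in the definitions above, with the following property. If $\|f^*\ph\|_{2,1}\leq c_0$ and $\Lambda\|\beta\|\leq c_0$, then $f+V$ is a smooth coassociative immersion for some normal field $V$ with $\|V\|_{1,w}\leq C\|\beta\|$.

The same holds if the $L^2$ norm is added to both $\|\cdot\|$ and $\|\cdot\|_{1,w}$. The field $V$ is invariant under any subgroup of $\Gt$ preserving the data.
\end{lemma}

\begin{proof}
The homotopy formula gives
\[
(f+V)^*\ph=d\big(\beta+I_+V+I_-V+S(V)\big).
\]
Here $I_\pm V$ are the self-dual and anti-self-dual parts of $\iota_V\ph|_L$. The form $S(V)$ is a sum of terms of the types $V\,dV$ and $V\,dV\,dV$, and $dS(V)$ is a sum of quadratic and cubic terms in $dV$. Hence, for $\Lambda\|V\|_{1,w}\leq1$ and $\Lambda\|V'\|_{1,w}\leq1$,
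\[
\|S(V)-S(V')\|\leq C\Lambda(\|V\|_{1,w}+\|V'\|_{1,w})\|V-V'\|_{1,w}.
\]
The condition $\ph=0$ cuts out the coassociative Grassmannian transversally. So $I_+$ is uniformly invertible and $\|I_-V\|\leq Cc_0\|V\|_{1,w}$. These estimates persist when $L^2$ norms are added. Therefore
\[
V\longmapsto-I_+^{-1}P\big(\beta+I_-V+S(V)\big)
\]
is a contraction of a ball of radius $C\|\beta\|$. Its fixed point satisfies $(f+V)^*\ph=0$, and is invariant by uniqueness. Finally $f+V$ is a minimal immersion of class $C^{1,1/2}$, so elliptic regularity gives smoothness and estimates on higher derivatives.
\end{proof}

\section{The Harvey--Lawson Neck}\label{necksec}

We recall the examples of~\cite[Section IV.3]{HL} in our notation. Fix a constant anti-self-dual form $c$ on $\R^4$ with $|c|=|\omega_1|$. Write $r=|x|$ and $c=\frac12d(r^2\theta)$, where $\theta$ is the corresponding contact form on $S^3$. The form
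\[
\Omega=r\,dr\wedge\theta-\tfrac12r^2d\theta=\sum h_i\omega_i
\]
is self-dual, and $h:S^3\to S^2$ is a Hopf map which pulls the area form back to $-2\,d\theta$. Given a curve in the $(r,s)$ plane, consider the set of points $(rp,s\,h(p))$ with $p\in S^3$. On this set
\[
\ph=\tfrac12\big((r^2-4s^2)\,ds+4rs\,dr\big)\wedge d\theta ,
\]
which vanishes when $s(5r^2-4s^2)^2$ is constant. The ray $s=\frac{\sqrt5}2r$ gives the \emph{Lawson--Osserman cone}. The curve
\[
r^2=\tfrac45s^2+s^{-1/2},\qquad 0<s<\infty,
\]
gives the \emph{neck} $N\cong S^3\times\R$. As $s\to0$ it is a graph over $\R^4$ with $s=r^{-4}+O(r^{-14})$. As $s\to\infty$ it is asymptotic to the Lawson--Osserman cone with rate $-\frac32$. We call an end \emph{planar}, or an \emph{LO end}, if it is asymptotic to a $\Gt$ image of $\R^4$, or of this cone.

\begin{lemma}\label{blemma}
The $1$-form $b=\sqrt s\,\theta$ on $N$ has self-dual differential. It is $O(s^{-1/2})$ on the LO end and equals $r^{-2}\theta+O(r^{-13})$ on the planar end. For a constant anti-self-dual form $v$,
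\begin{equation}\label{paireq}
\int_{S^3}v\wedge\theta=-\pi^2\langle v,c\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The metric on $N$ is $dr^2+ds^2+r^2\theta^2+(r^2+4s^2)g_H$, where $g_H$ is the horizontal metric on $S^3$, with area form $\frac12d\theta$. Along the curve,
\[
dr^2+ds^2=\Big(\frac{r^2+4s^2}{4rs}\Big)^2ds^2 .
\]
So the two terms of $db=\frac1{2\sqrt s}ds\wedge\theta+\sqrt s\,d\theta$ both have length $2\sqrt s/(r^2+4s^2)$. Thus $db$ is self-dual or anti-self-dual throughout. It is self-dual because it is asymptotic to $-2r^{-4}\Omega$ on the planar end. The asymptotics of $b$ are immediate, and~\eqref{paireq} is Stokes' theorem on the unit ball.
\end{proof}

\begin{thm}\label{necthm}
Let $X$ be a closed oriented $4$-manifold. Suppose that the complement of a finite set in $X$ has a coassociative immersion inducing its orientation, with $Q$ planar ends and all other ends LO ends. Then $\chi(X)+3\sigma(X)=2Q$.
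\end{thm}

\begin{proof}
Let $p_1$ and $e$ be the Pontryagin and Euler forms of the induced metric. By the Gauss and Ricci equations, the Pontryagin form of the normal bundle is $-p_1$. This bundle is isomorphic, with its connection, to $\Lambda^2_+$, whose Pontryagin form is $p_1+2e$. Hence $p_1+e=0$ pointwise.

At a large radius $T$, interpolate to the exact cone metric on each end. Then close the end with a ball, whose metric is a dilate of one fixed in advance for each type of cone. The interpolation regions contribute $o(1)$ to $\int(p_1+e)$ as $T\to\infty$, and the balls contribute constants $k_{\mathrm{pl}}$ and $k_{\mathrm{LO}}$. So $\chi(X)+3\sigma(X)$ is the sum of these constants over the ends. The plane and $N$ both compactify to $S^4$. This gives $k_{\mathrm{pl}}=2$ and $k_{\mathrm{pl}}+k_{\mathrm{LO}}=2$.
\end{proof}

\section{Coassociative Submanifolds with Conical Ends}

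We first combine eight necks into one piece whose planar end decays faster than that of $N$. We then use this piece to correct almost coassociative immersions, and finally construct such immersions from branched covers. We write $d^-$ for the anti-self-dual part of $d$ on $1$-forms.

\subsection{A coassociative with eight Lawson--Osserman ends}

We need some facts about closed self-dual, or anti-self-dual, forms on $\R^4\setminus\{0\}$ with coefficients homogeneous of degree $-k$. The coefficients are harmonic. Inversion reverses the duality and changes the degree to $k-4$. For $k=2$ the form is $r^{-2}$ times a constant form, so being closed it is zero. For $k=3$ it is zero because there are no harmonic functions of degree $-1$. For $k=4$ it corresponds under inversion to a constant form.

\begin{prop}\label{Gprop}
There is a coassociative immersion $G$ of $\R^4$ minus eight points with the following properties.
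\begin{enumerate}
\item The punctures are LO ends of rate $-\frac32$, and the remaining end is a graph $y=O(r^{-5})$.
\item Let $v$ be a closed anti-self-dual form on $G$. If $v=O(r^{1/2})$ on the planar end and $v=O(r^{-\kappa})$ on the LO ends for some $\kappa>\frac52$, then $v=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $\Gamma$ be the quaternion group of order eight, in the factor $\mathrm{SU}(2)\subset\mathrm{SO}(4)$ which acts trivially on $\R^3$. It acts freely on $S^3$, and on $\Lambda^2_-$ by half turns about three orthogonal axes. It fixes no nonzero element of $\Lambda^2_-$. Choose $c$ so that its orbit spans $\Lambda^2_-$.

Fix a unit vector $p_1\in\R^4$ and a small $\ep>0$. Let $N_1,\dots,N_8$ be the images of $p_1+\ep N$ under $\Gamma$, with centres $p_j$ and forms $c_j$. Put $r_j=|x-p_j|$. For $r_j\geq2\ep$ the planar end of $N_j$ is a graph $y^j=O(\ep^5r_j^{-4})$. Choose cutoffs $\chi_j$, permuted by $\Gamma$, such that $\chi_j=0$ where $r_k\leq\sqrt\ep$ for some $k\neq j$, and $\chi_j=1$ where $r_k\geq2\sqrt\ep$ for all $k\neq j$.

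Let $G_0$ be the graph of $\sum\chi_jy^j$ over the set where all $r_j\geq\sqrt\ep$, completed by the remaining parts of the $N_j$. A fixed multiple of the distance to $\{p_1,\dots,p_8\}$ is a scale $\tau$, and $\tau\geq\ep/C$. Constants below do not depend on $\ep$.

On the graph of $y^j$ the form $\mu$ is closed and $O(\ep^5r_j^{-4})$. It therefore equals $d\xi_j$ with $\xi_j=O(\ep^5r_j^{-3})$. Put
\[
\beta=\mu|_{G_0}-\sum d(\chi_j\xi_j).
\]
This vanishes where some $r_j\leq\sqrt\ep$, and extends by zero to a primitive of $\ph|_{G_0}$. It is the sum of $-\sum d\chi_j\wedge\xi_j$ and cubic terms of size $O(\ep^{15}\tau^{-14})$ supported where $\tau\geq\sqrt\ep/C$. The first term is $O(\ep^{9/2})$ on a set of volume $O(\ep^2)$. With the weight $w=\tau^{-2}$ we get
\[
\|\beta\|+\|\beta\|_{L^2}\leq C\ep^{11/2},\qquad \|\ph|_{G_0}\|_{2,1}\leq C\ep^4,\qquad \Lambda\leq C\ep^{-3}.
\]

For an $L^2$ form $\alpha$, let $\alpha'$ be its component orthogonal to the differentials of compactly supported $1$-forms. Then $d\alpha'=d\alpha$ and $d*\alpha'=0$. So $P\alpha=\alpha'+*\alpha'$ is self-dual, $dP\alpha=d\alpha$, and $\|P\alpha\|_{L^2}\leq2\|\alpha\|_{L^2}$. Interior elliptic estimates make $P$ a corrector for the norms including $L^2$. Lemma~\ref{pertlemma} gives a $\Gamma$-invariant coassociative $G=G_0+V$ with
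\begin{equation}\label{Veq}
V=O(\ep^{11/2}\tau^{-2}).
\end{equation}

\emph{Proof of (1).} The claim about the LO ends follows from~\eqref{Veq}. The planar end is a graph $y=O(r^{-2})$ with $d(\sum y_i\omega_i)=dy_{123}=O(r^{-9})$, so $\Delta y=O(r^{-10})$. Up to $O(r^{-5})$, the form $\sum y_i\omega_i$ is thus a sum of closed self-dual forms homogeneous of degrees $-2$, $-3$ and $-4$. The first two vanish. The third corresponds to a $\Gamma$-invariant element of $\Lambda^2_-$, so it vanishes too.

\emph{Proof of (2).} The metric on the planar end is Euclidean up to $O(r^{-12})$. The same kind of expansion gives $v=v_\infty+O(r^{-3})$ with $v_\infty\in\Lambda^2_-$. We identify $G$ with $G_0$; this changes the graph coordinates only by $O(r^{-7})$.

Let $\tilde v=d(\frac12\chi\,\iota_xv_\infty)$, where $\chi$ is supported in the part $r\geq3$ of the planar end and equals $1$ for $r\geq4$. The closed form $\zeta=v-\tilde v$ is $O(\tau^{-5/2})$ on every end, and it is exact because $H^2(G)=0$. On a cross-section $S^3$ of radius $T$, the integral of $\xi\wedge d\xi$ is the same for all primitives $\xi$ of $\zeta$, and is $O(T^{-1})$. Hence $\int\zeta\wedge\zeta=0$. Since $\zeta^+=-\tilde v^+$,
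\begin{equation}\label{zetaeq}
\|\zeta\|_{L^2}=\sqrt2\,\|\tilde v^+\|_{L^2}\leq C|v_\infty| .
\end{equation}
It remains to prove that $v_\infty=0$.

Transport the form of Lemma~\ref{blemma} to $N_j$ and multiply it by $\ep^{-2}\chi_j$. Using the coordinate $x$ on the graph, this gives a $1$-form $b_j$ on $G$. Away from the cutoff, $db_j$ is $O(\tau^{-4})$ on the graph and $O(\ep^{-5/2}\tau^{-3/2})$ on the rest of $N_j$. There are three contributions to $d^-b_j$.
\begin{itemize}
\item The cutoff gives $O(\ep^{-1/2})$ on a set of volume $O(\ep^2)$.
\item The metrics of $N_j$ and $G_0$ differ by $O(\ep^{10}\tau^{-10})$, and only where $\tau\geq\sqrt\ep/C$.
\item The metrics of $G_0$ and $G$ differ by $O(\ep^{11/2}\tau^{-3})$.
\end{itemize}
Their $L^2$ norms are $O(\ep^{1/2})$, $O(\ep^4)$ and $O(\ep^{1/2})$. On the support of $\tilde v$ we also have $d^-b_j=O(\ep^{11/2}r^{-7})$.

Apply Stokes' theorem to $v\wedge db_j=v\wedge d^-b_j$. The LO ends contribute nothing, because $\kappa>\frac52$. By~\eqref{paireq} and~\eqref{zetaeq},
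\[
\pi^2|\langle v_\infty,c_j\rangle|=\Big|\int_G(\zeta+\tilde v)\wedge d^-b_j\Big|\leq C\ep^{1/2}|v_\infty| .
\]
The $c_j$ span $\Lambda^2_-$, so $v_\infty=0$ once $\ep$ is small.
\end{proof}

We fix $G$ from now on, with a scale $\tau_G$ comparable to the radius on its ends. We use the following theorem of Lockhart and McOwen~\cite{LM}; see~\cite{Ma} for H\"older spaces. On a $4$-manifold with conical ends, $d^*\oplus d^-$ is Fredholm between spaces with power weights, provided that the exponent at each end avoids a discrete set. On a planar end this set consists of integers. If the target has weight $w$, the image is the annihilator of the adjoint solutions which are $O(\tau^{-4}w^{-1})$.

Fix $\lambda\in(-\frac32,-1)$ which is not exceptional for the LO ends. Let $w_G$ equal $\tau_G^{-9/2}$ on the planar end and $\tau_G^\lambda$ on the LO ends.

\begin{lemma}\label{Ginvlemma}
On $G$ the operator $d^-$ has a right inverse which is bounded from $\|\cdot\|_{0,w_G}$ to $\|\cdot\|_{1,\tau_Gw_G}$.
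\end{lemma}

\begin{proof}
Since $d^*\oplus d^-$ is Fredholm, $d^-$ has closed range of finite codimension. Its annihilator consists of the adjoint solutions whose function component is zero. These are closed anti-self-dual forms which are $O(r^{1/2})$ on the planar end and $O(r^{-4-\lambda})$ on the LO ends. They vanish by Proposition~\ref{Gprop}. So $d^-$ is onto, and the Fredholm property supplies a bounded right inverse.
\end{proof}

\subsection{Correcting an almost coassociative immersion}

Let $f:M\to\R^7$ be an immersion of an oriented $4$-manifold. Assume that $M$ is the union of a compact set and finitely many ends, each mapped diffeomorphically onto a set $\{|x|\geq1\}\times\{y_0\}$. Write $M_T$ for the compact set obtained by deleting the parts $|x|>T$ of the ends.

\begin{thm}\label{corrthm}
There is a universal $\eta>0$ with the following property. Suppose that $f^*\ph=d\beta$, where $\beta$ vanishes on the ends, and that $\rho>0$ is a function on $M$ such that:
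\begin{enumerate}
\item[(a)] $\rho$ is $\frac1{100}$-Lipschitz, and $\frac1{200}|x|\leq\rho\leq\frac1{100}|x|$ on the parts $|x|\geq2$ of the ends;
\item[(b)] for each $p$, after moving $f(p)$ to the origin and dilating by $1/\rho(p)$, the ball of radius $20$ about $p$ is an oriented graph over a domain in a coassociative plane, of a map with $C^6$ norm at most $\eta$, and $\beta$ has $C^5$ norm at most $\eta$ there.
\end{enumerate}
Then the complement of a finite set in $M$ has a coassociative immersion. Each puncture is an LO end, and each end of $M$ is asymptotic with rate $\lambda$ to the same plane as before.
\end{thm}

\begin{proof}
We choose small constants $\delta$, $\ep$ and $\eta$, in this order. The constants $C_1,C_2,C_3$ depend only on $G$ and $\lambda$, while $C$ may also depend on $\delta$.

Put $\ell=\delta\rho$. Let $\mathcal P\subset M_6$ be maximal such that the balls $B(p,4\ell(p))$, $p\in\mathcal P$, are disjoint. It is finite, and every point of $M_6$ is within $10\ell$ of it. Near $p\in\mathcal P$ we write $\ell$ for $\ell(p)$, and $r$ for the distance from $f(p)$ in the plane of (b).

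\emph{The approximate solution.} Move $\ep\ell G$ by $\Gt\ltimes\R^7$ so that its planar end is asymptotic to this plane and centred at $f(p)$. Call the result $G_p$. On $\ell\leq r\leq2\ell$, both $M$ and the planar end of $G_p$ are graphs, of sizes $O(\eta\ell)$ and $O(\ep^6\ell)$. Interpolate between them with a cutoff $\chi$, keeping $G_p$ inside and $M$ outside. Doing this at every $p$ gives an immersion of a manifold $L$, which is $M$ with $8|\mathcal P|$ points removed.

In coordinates adapted to the plane, $\beta-\mu|_M=d\xi$ on the ball and $\mu|_{G_p}=d\xi'$ on the annulus, with $\xi=O(\eta\ell^2)$ and $\xi'=O(\ep^6\ell^2)$. The form
\[
\mu|_L+d(\chi\xi)-d\big((1-\chi)\xi'\big)
\]
joins $\beta$ outside to $0$ inside. This defines a primitive $\beta_L$ of $\ph|_L$.

On the inserted part of $G_p$ take $\tau=\ep\ell\tau_G$ and $w=\ell\ep^{-9/2}w_G$. On its planar end these are comparable to $r$ and $\ell(\ell/r)^{9/2}$. Elsewhere take $\tau=w=\ell$, with $w$ multiplied by $|x|^{\lambda-1}$ on the ends of $M$. Then
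\begin{equation}\label{erreq}
\|\beta_L\|+\|\ph|_L\|_{2,1}\leq C(\ep^6+\eta),\qquad\Lambda\leq C\ep^{-11/2}.
\end{equation}

We claim that $d^-$ has a right inverse $T$ on $L$ with $\|T\psi\|_{1,\tau w}\leq C\|\psi\|_{0,w}$. Granting this, $P\alpha=\alpha-dT\alpha^-$ is self-dual and $dP\alpha=d\alpha$. By elliptic regularity $P$ is a corrector. Taking $\ep$ small and $\eta\leq\ep^6$, we conclude by~\eqref{erreq} and Lemma~\ref{pertlemma}.

To prove the claim, let $\psi$ be anti-self-dual with $\|\psi\|_{0,w}=1$. We solve $d^-\xi=\psi$ approximately in four steps, each linear in $\psi$.

\emph{Step 1: the inserted pieces.} Cut $\psi$ off in $\ell/4\leq r\leq\ell/2$, keeping the inner part. Solve for that part on $G_p$ by Lemma~\ref{Ginvlemma}, and cut the solution off in $\ell/2\leq r\leq\ell$. The remainder $\psi_1$ vanishes on the parts of the $G_p$ inside $r=\ell/4$. By scale invariance, $\|\psi_1\|_{0,w}\leq C_1$.

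Where $r\geq\sqrt\ep\,\ell$ we identify $L$ and $M$ as graphs. Their metrics differ there by $O(\ep^3+\eta)$. We now regard $\psi_1$ as an anti-self-dual form on $M$, and account for the difference in Step 4.

\emph{Step 2: the ends of $M$.} On $\R^4$ the operator $2d^*\Delta^{-1}$ is a right inverse of $d^-$. It is convolution with a kernel $\Phi$ homogeneous of degree $-3$. It takes forms of rate $\lambda$ to forms of rate $\lambda+1$, since $-4<\lambda<-1$.

On each end, cut $\psi_1$ off in $3\leq|x|\leq4$, keeping the outer part. Convolve with $\Phi$ and cut the result off in $2\leq|x|\leq3$. The new remainder $\psi_2$ is supported in $M_4$ and has bounded norm. Moreover $|\psi_2|\leq C_2\ell$, because the size of the cutoff error depends only on the weighted supremum of $\psi_1$.

\emph{Step 3: point sources.} Cover $M_4$ by balls $B(q,\rho(q))$ whose tenfold enlargements have bounded overlap, and split $\psi_2$ by a partition of unity. Consider one piece $\psi'$. Work in the chart (b) at $q$, dilated so that $\rho(q)=1$, and use the flat metric for now.

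Assign each point of the support of $\psi'$ to a nearest point $p\in\mathcal P$. Let $m_p\in\Lambda^2_-$ be the integral of $\psi'$ over the cell assigned to $p$. With a cutoff $\chi$ equal to $1$ on $B_3$ and supported in $B_4$, put
\[
\xi'=\chi\cdot\Phi*\Big(\psi'-\sum m_p\delta_p\Big).
\]
On the complement of $\mathcal P$,
\[
d^-\xi'-\psi'=\Big(d\chi\wedge\Phi*\big(\psi'-\sum m_p\delta_p\big)\Big)^-.
\]
The source has integral zero on each cell. The cells have diameter $O(\delta)$ and lie at distance at least $1$ from the support of $d\chi$. So the right side is $O(\delta\sup|\psi'|)$ in $C^1$, with a universal constant. Summing over the charts leaves an error of weighted norm at most $C_3\delta$. We fix $\delta$ so that $C_3\delta\leq\frac14$.

\emph{Step 4: removing the poles.} Let $\xi_0$ be the sum of the $1$-forms from Steps 2 and 3. By the Schauder estimates, $\xi_0$ satisfies the required bound away from $\mathcal P$. Near $p\in\mathcal P$ it is bounded by $C\ell^2(\ell/r)^3$ in the scaled $C^{1,1/2}$ norm.

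Cut $\xi_0$ off in $\sqrt\ep\,\ell\leq r\leq2\sqrt\ep\,\ell$ and extend it by zero over the rest of $G_p$. The resulting error is $O(\ell(\ell/r)^4)$, which on this annulus is $O(\ep^{1/4}w)$. Passing between the flat metrics, the metric of $M$ and that of $L$ adds an error of norm $O(\ep^3+\eta)$.

We have built a bounded operator $T_0$ with $\|d^-T_0-1\|\leq\frac14+C(\ep^{1/4}+\eta)$. This is at most $\frac12$ for small $\ep$ and $\eta$, and we take $T=T_0(d^-T_0)^{-1}$.
\end{proof}

\subsection{Branched covers of the $4$-sphere}\label{coversec}

Let $X$ be a closed connected oriented smooth $4$-manifold. We consider smooth branched covers $\pi:X\to S^4$ which preserve orientation and are local diffeomorphisms off a surface $R\subset X$. Near $R$ we require one of the models
\begin{equation}\label{modeleq}
(u,\zeta)\mapsto(u,\zeta^2),\qquad (u,\zeta)\mapsto(u,\zeta^3+u\zeta)
\end{equation}
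in complex coordinates compatible with the orientations. The second occurs at finitely many points, the \emph{cusps}. The map $\pi|_R$ is to be injective except for finitely many transverse double points away from the cusps. We call such covers \emph{admissible}.

Piergallini~\cite{P} proved that every closed connected oriented PL $4$-manifold is a simple $4$-fold cover of $S^4$ branched over a transversally immersed PL surface. The two monodromies at each double point are disjoint transpositions; see also~\cite[Section 1]{IP}. PL and smooth structures agree in dimension four, so $X$ has an admissible cover of degree $4$. Adding an unknotted branch sphere and a new sheet raises the degree by one without changing $X$.

\begin{lemma}\label{connlemma}
For every $Q\geq4$ there is an admissible cover $X\to S^4$ of degree $Q$ with $R$ connected and non-orientable.
\end{lemma}

\begin{proof}
Start with any admissible cover of degree $Q$. Its monodromy group is transitive and generated by transpositions, so it is the symmetric group. Hence any two components of $R$, possibly equal, have images joined by an arc whose interior misses $\pi(R)$ and along which their meridians have monodromies $(12)$ and $(23)$. A ball $D$ around this arc meets $\pi(R)$ in two standard discs. Its preimage is a union of balls, and $\pi(R)\cap\partial D$ is the two-component unlink.

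We use the move of Montesinos~\cite{Mo}, which inserts three half twists in two strands with monodromies $(12)$ and $(23)$. The trace of the move in $S^3\times[0,1]$ is a surface with one singular point, the cone on a trefoil. For one of the two senses of twisting, the cover near that point is the second model in~\eqref{modeleq}. That model is a ball, so the total space over $S^3\times[0,1]$ is a product.

Appendix~\ref{appsec} gives three such moves, all in this sense, which turn the unlink into a knot, then a second knot, and then the unlink again. The final monodromy is still transitive on the three sheets involved. So the final cover of $S^3$ is isomorphic to the initial one, and we may insert the three traces as a collar along $\partial D$.

This removes balls from $X$ and glues balls back in. It preserves the diffeomorphism type, since every diffeomorphism of $S^3$ extends over the ball~\cite{C}. The two discs are replaced by a connected surface with two boundary circles. Each move lowers the Euler characteristic by one, so this surface has Euler characteristic $-1$ and is non-orientable. We repeat the operation until $R$ is connected, performing it at least once.
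\end{proof}

Fix such a cover. Take $\infty$ to be a regular value and arrange that $\pi(R)\subset\{|x|<\frac14\}$. Along $R$ we have the rank two bundles
\[
K=\ker d\pi,\qquad \Pi=\operatorname{im}d\pi\subset\R^4,\qquad\Pi^\perp .
\]
A local orientation of $R$ orients $\Pi$. The models~\eqref{modeleq} then give complex structures on $K$ and $\Pi^\perp$. Away from the cusps these are characterized by the quadratic part of $\pi$, as a map $K\to\Pi^\perp$, being $\zeta\mapsto\zeta^2$.

By local isotopies of the target, applied on the sheets near $R$, we arrange two things. First, near each cusp $\pi$ is the model~\eqref{modeleq} in Euclidean unitary coordinates on $\R^4$. Second, the complex structure on $\Pi^\perp$ is everywhere the Euclidean rotation by a right angle. The second is possible because the conformal structures on a plane form a contractible space.

Rotating $\Pi$ and $\Pi^\perp$ by right angles defines a complex structure $J$ on $\R^4$ at each point of $R$. We obtain a fourth bundle $E=E_J\subset\R^3$. Reversing the local orientation conjugates all these complex structures. So each bundle has an integer Euler number $e$, with coefficients twisted by the orientation of $R$.

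\begin{lemma}\label{eulerlemma}
We have $e(E)-e(K)=\chi(X)+3\sigma(X)-2Q$.
\end{lemma}

\begin{proof}
Let $k$ be the number of cusps. Counting preimages gives $\chi(X)=2Q-\chi(R)-k$. The map $d\pi:TR\to\Pi$ is an isomorphism except at the cusps, where it has zeros of index $+1$. Hence $e(\Pi)=\chi(R)+k$, and
\[
\chi(X)-2Q=-e(\Pi).
\]

By Thom's formula~\cite{Th,Ro}, the signed number of points at which a generic bundle map $TX\to\pi^*TS^4$ has rank two is $p_1(X)=3\sigma(X)$, up to a universal sign. The map $d\pi$ has rank two exactly along $R$. The normal space to the rank two locus is $\operatorname{Hom}_{\R}(K,\Pi^\perp)$. The derivative of $d\pi$ maps the normal bundle of $R$ isomorphically onto the complex linear part of this space, since the Jacobians $2\zeta$ and $3\zeta^2+u$ vanish transversally. So the signed number is the Euler number of the antilinear part, which is $K\otimes\Pi^\perp$. This gives
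\[
3\sigma(X)=-e(K)-e(\Pi^\perp).
\]
The sign is fixed by the double cover $\CP^2\to S^4$ ramified along $\mathbb{RP}^2$, for which $e(K)=-1$ and $e(\Pi^\perp)=-2$.

Finally $E\cong(\Pi\otimes\Pi^\perp)^{-1}$ by~\eqref{cxeq}, so $e(E)=-e(\Pi)-e(\Pi^\perp)$. The three identities give the lemma.
\end{proof}

\subsection{Coassociatives from branched covers}\label{mainsec}

We can now prove the converse of Theorem~\ref{necthm}.

\begin{thm}\label{mainthm}
Let $X$ be a closed connected oriented smooth $4$-manifold with $\chi(X)+3\sigma(X)=2Q$ and $Q\geq4$. Then the complement of some finite set in $X$ has a proper coassociative immersion in $\R^7$ inducing the given orientation. It has $Q$ planar ends, asymptotic to distinct parallel planes, and all its other ends are LO ends.
\end{thm}

\begin{proof}
Take the cover of degree $Q$ from Section~\ref{coversec}, and let $M=X\setminus\pi^{-1}(\infty)$. Since $R$ is connected, Lemma~\ref{eulerlemma} gives a complex linear isomorphism $K\to E$. After a homotopy we may suppose that near each cusp it is $d\zeta$, where $E$ is identified with $\C$ by $z_3$. Choose a smooth map $y:M\to\R^3$ such that:
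\begin{itemize}
\item along $R$, $dy$ restricts to this isomorphism on $K$;
\item near each cusp, $y=\zeta\in E$;
\item $y$ is constant on each of the $Q$ components of $\{|\pi|\geq\frac12\}$, with distinct values.
\end{itemize}
For $0<a<1$, the map $f_a=(\pi,ay)$ is an immersion, and
\[
f_a^*\ph=-a\Theta+a^3\Theta',\qquad\Theta=\sum dy_i\wedge\pi^*\omega_i,\qquad\Theta'=dy_{123}.
\]
Near the cusps $f_a$ is a complex surface for every $a$, so $\Theta=\Theta'=0$ there. We show that $f_a$ satisfies the hypotheses of Theorem~\ref{corrthm} for small $a$. Constants below do not depend on $a$.

\emph{The geometry near $R$.} Choose a tubular neighbourhood of $R$. Its fibres can be taken tangent to $K$ outside small neighbourhoods of the cusps, on which $\Theta=\Theta'=0$. Outside those neighbourhoods use local coordinates $(u,\zeta)$, with $u$ on $R$ and $\zeta$ complex linear on the fibres. Then $\pi(u,\zeta)=\pi(u,0)+O(|\zeta|^2)$.

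Let $m$ be $a^2$ plus a smooth function which is comparable to $|\zeta|^2$ near $R$, positive off $R$, and equal to $1$ for $|\pi|\geq\frac12$. The metric of $f_a$ is uniformly equivalent to $|du|^2+m|d\zeta|^2$. Around a point where $m=m_0$, use the coordinates $u/m_0$ and $\zeta/\sqrt{m_0}$. In these coordinates $f_a/m_0$ has uniformly bounded derivatives of each positive order, and its differential is uniformly injective. So, away from the cusps, $f_a$ has bounded geometry at the scale $m$.

\emph{The error.} We claim that the coefficient in $\Theta$ of a term with $j$ factors from $d\zeta,d\bar\zeta$ is $O(|\zeta|^j)$. Work along one fibre, with coordinates $z_1,z_2,z_3,y_1$ adapted to $\Pi$, $\Pi^\perp$ and $E$ at its centre. Call a $1$-form \emph{bounded} if its $du,d\bar u$ coefficients are $O(1)$ and its $d\zeta,d\bar\zeta$ coefficients are $O(|\zeta|)$. The forms $dz_1$, $dz_2$ and $dy_1$ are bounded. For some nonzero constants $k_1$ and $k_2$,
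\[
dz_2=k_1\zeta\,d\zeta+O(|\zeta|^2),\qquad dz_3=k_2\,d\zeta+(\text{a bounded form}).
\]
By~\eqref{cxeq}, $\Theta=dy_1\wedge\pi^*\omega_1+\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)$. Every term is a product of bounded forms, except for one containing $dz_1\wedge dz_2\wedge d\zeta$. Since $dz_2\wedge d\zeta=O(|\zeta|^2)$, the claim follows. In particular $|f_a^*\ph|\leq Ca$ in the induced metric.

Let $H$ and $H'$ be the primitives of $\Theta$ and $\Theta'$ obtained by radial integration in the fibres. Neither has a $d\zeta\wedge d\bar\zeta$ term. The terms of $H$ with no fibre differential are $O(|\zeta|^2)$, and those with one are $O(|\zeta|^3)$. All coefficients of $H'$ are $O(|\zeta|)$. So $|H|\leq Cm$ and $|H'|\leq C$ in the induced metric. The coefficients are smooth and independent of $a$, so the same bounds hold for derivatives at the scale $m$.

The forms $\Theta$ and $\Theta'$ also have the global primitives $\sum y_i\pi^*\omega_i$ and $y_1\,dy_{23}$. For $|\pi|\geq\frac12$ the first is exact and the second is zero, so both can be made to vanish for $|\pi|\geq\frac34$. Since $R$ is connected and non-orientable, $H^2(R;\R)=0$. The global primitives therefore differ from $H$ and $H'$ by exact forms near $R$. After shrinking the tubular neighbourhood, we can thus extend $H$ and $H'$ to primitives on $M$ which vanish for $|\pi|\geq\frac34$. Then $\beta=-aH+a^3H'$ satisfies
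\begin{equation}\label{betaeq}
d\beta=f_a^*\ph,\qquad\beta=O(am),
\end{equation}
with derivatives measured at the scale $m$.

\emph{The function $\rho$.} Choose a compact neighbourhood $Z$ of the cusps such that $f_a$ is complex and $\beta=0$ near $Z$, and the estimates above hold outside $Z$. The induced metric dominates $\pi^*g_{\R^4}$. So the distance from $Z$ to the support of $\beta$ is bounded below independently of $a$.

Fix a small $\delta'>0$, independent of $a$, with two properties on $M_1\setminus Z$. The function $\delta'm$ has gradient at most $\frac1{100}$. At the scale $\delta'm$, the ball of radius $20$ is a graph over its tangent plane with $C^6$ norm at most $\eta/2$. Put $\rho_0=\delta'm$ on $M_1\setminus Z$. On $Z$ let $\rho_0$ be a positive constant, depending on $a$, small enough for (b) to hold at that scale. Define
\[
\rho(p)=\inf_{q\in M_1}\Big(\rho_0(q)+\tfrac1{100}\operatorname{dist}(p,q)\Big).
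\]

If $\delta'$ is small enough, then (a) holds, $\rho=\delta'm$ on the support of $\beta$, and the balls $B(p,20\rho(p))$ centred on the ends lie where $f_a$ is flat and $\beta=0$. The tangent planes of $f_a$ are within $O(a)$ of coassociative planes. The orientations agree, since they do on the ends and $M$ is connected. By~\eqref{betaeq}, the norm of $\beta$ in (b) is $O(a)$, with a constant depending on $\delta'$. So (b) holds for small $a$, and Theorem~\ref{corrthm} completes the proof.
\end{proof}

\section{Some Examples}\label{exsec}

In this section we say that $X$ \emph{occurs} if the complement of a finite set in $X$ has a coassociative immersion with only planar and LO ends, inducing the orientation of $X$. Such an immersion is complete and has Euclidean volume growth.

\subsection{Manifolds which occur}

If $X$ is simply connected, then $\chi=2+b_2$, and we may orient $X$ so that $\sigma\geq0$. So every simply connected closed smooth $4$-manifold with $b_2\geq6$ occurs for some orientation. For example, the K3 surface with its reversed orientation occurs with $36$ planar ends. So do the infinitely many smooth manifolds homeomorphic to it~\cite{FS}.

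Connected sum with $\CP^2$ raises $\chi+3\sigma$ by $4$. Hence, for every closed connected oriented $X$, the manifold $X\#k\CP^2$ occurs for all large $k$. Punctures do not change the fundamental group. So every finitely presented group is the fundamental group of a complete immersed coassociative with conical ends.

Many aspherical manifolds occur as well. A product of surfaces of genera $g\geq2$ and $g'\geq3$ occurs with $2(g-1)(g'-1)$ planar ends. A closed oriented hyperbolic $4$-manifold has signature zero, so it occurs whenever $\chi\geq8$.

\subsection{Manifolds which do not occur}

By Theorem~\ref{necthm}, no $X$ with $\chi+3\sigma<0$ occurs. This excludes the K3 surface with its complex orientation, for which $\chi+3\sigma=-24$. It also excludes, in both orientations, the product of $S^2$ with a surface of genus at least two, and $\#k(S^1\times S^3)$ for $k\geq2$.

\begin{rmk}
The range $0\leq\chi+3\sigma\leq6$ remains open in general, although some manifolds in it do occur. The plane, $N$ and $G$ all give $S^4$. The branch $4s^2>5r^2$ of the Harvey--Lawson family gives $\overline{\CP}{}^2$, with no planar end.
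\end{rmk}

\appendix

\section{Three Cusps Between Two Unlinks}\label{appsec}

We exhibit the moves used in Lemma~\ref{connlemma}. Essential simple closed curves on a sphere with four marked points correspond to slopes $\pm(p,q)$, with $p$ and $q$ coprime. Each slope also determines a trivial two-string tangle. Two such tangles form a two-bridge link whose determinant is the absolute value of the determinant of their slopes. Equal slopes give the unlink, and determinant $3$ gives a trefoil.

Write the unlink as the union of two tangles of slope $(1,0)$, one component having monodromy $(12)$ and the other $(23)$. An arc of slope $(0,1)$ joins marked points whose monodromies along it are distinct. The same holds for every slope $(n,1)$. Indeed, these arcs are obtained from the first by half twists about the slope $(1,0)$, which preserve the monodromy. The cube of the half twist about any of them is therefore a Montesinos move, and it too preserves the monodromy on the marked sphere.

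Let $\epsilon=\pm1$ record the sense of twisting. The cube of the half twist about the slope $(\epsilon n,1)$ acts on slopes by
\[
(p,q)\longmapsto(p,q)+3\epsilon(p-\epsilon nq)\,(\epsilon n,1).
\]
Applying this to one of the two tangles for $n=0,1,2$ in turn gives
\[
(1,0)\longmapsto(1,3\epsilon)\longmapsto(-5,-3\epsilon)\longmapsto(1,0).
\]
The successive links are the unlink, two trefoils and the unlink, for either value of $\epsilon$. This computation is a form of the classical relation among the monodromies of the four singular fibres of the Hesse pencil.

\end{document}
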